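# Cell Finding: An $\widetilde O(d\log n)$ Query Deterministic Algorithm for the Point Location Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic linear decision tree of depth $O(d\log^2 d\cdot\log(2+n/d))$ that locates an unknown point among $n$ arbitrary hyperplanes in $\mathbb R^d$. This is optimal up to the factor $\log^2 d$. The best previous deterministic bound we know of is the $\widetilde O(d^2\log n)$ bound of Ezra and Sharir. Nearly linear depth was known for randomized trees, by work of Hopkins, Kane, Lovett and Mahajan.

The tree is also nearly optimal for each individual arrangement. If the hyperplanes cut space into $N$ regions, its depth is $O(\log^3 d\cdot\log N)$, while every tree needs depth $\log N$. Our method resembles the determinant-based weighting of constraints that Lee and Sidford developed for linear programming, in a setting where the slacks can be compared but never read.

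## 1 Introduction

Point location is one of the basic problems of computational geometry. We are given $n$ hyperplanes in $\mathbb R^d$ and must determine on which side of each an unknown point $x$ lies. In one step we may test $x$ against any hyperplane we like. Sorting, nearest neighbor search, $k$-SUM and knapsack all reduce to this problem, as does learning a halfspace from membership queries.

The number of tests required has been studied since the work of Dobkin and Lipton in 1976 [DL76]. An arrangement with $N$ regions requires $\log N$ tests, which is $\Omega(d\log(n/d))$ for hyperplanes in general position. For arbitrary hyperplanes, the best deterministic upper bound has remained quadratic in $d$ [ES19].

In this paper we close this gap up to a factor of $O(\log^2 d)$. We also show that the counting bound $\log N$ is tight up to a factor of $O(\log^3 d)$ for *every* arrangement. Throughout, $\widetilde O(\cdot)$ hides factors polylogarithmic in $d$.

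### 1.1 Previous Work

The algorithm of Dobkin and Lipton [DL76] is exponential in the dimension. Meyer auf der Heide [MadH84] gave trees of polynomial depth for hyperplanes with bounded integer coefficients, and Meiser [Mei93] did so for all hyperplanes. Meiser locates $x$ in a simplex of the arrangement of a random sample and recurses on the hyperplanes that cross this simplex. Ezra and Sharir [ES19] replaced simplices by vertical prisms and reduced the depth to $\widetilde O(d^2\log n)$.

A second line of work comes from active learning. Kane, Lovett and Moran [KLM19] achieved depth $\widetilde O(d\log n)$ when the coefficients are polynomially bounded integers. They then treated general hyperplanes, at a larger polynomial cost, using the radial isotropic position of Barthe and Forster [KLM18, Bar98, For02]. The closest work to ours is that of Hopkins, Kane, Lovett and Mahajan [HKLM20], who obtained nearly linear depth for general hyperplanes with randomized trees.

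| Year | Authors | Depth | Type |
|---|---|---|---|
| 1976 | Dobkin and Lipton | $O(2^d\log n)$ | deterministic |
| 1993 | Meiser | $d^{O(1)}\log n$ | deterministic |
| 2019 | Ezra and Sharir | $\widetilde O(d^2\log n)$ | deterministic |
| 2020 | Hopkins, Kane, Lovett and Mahajan | $\widetilde O(d\log n)$ | bounded error |
| 2020 | Hopkins, Kane, Lovett and Mahajan | $d^{1+o(1)}\log n$ expected | zero error |
| 2026 | This paper | $O(d\log^2 d\cdot\log(2+n/d))$ | deterministic |
| 2026 | This paper | $O(\log^3 d\cdot\log N)$ | deterministic |

*Figure 1: Bounds that hold for arbitrary real coefficients.*

Fredman [Fre76] showed that the counting bound is tight, up to an additive linear term, for sorting with a restricted set of possible orders. We know of no comparable result for general arrangements, even with randomness.

### 1.2 Our Approach

Our approach resembles the path finding method of Lee and Sidford [LS13a, LS13b]. Their idea is that, seen from any one point, a large system of constraints behaves like a system whose size is its rank. They rescale the constraint matrix at the current point, obtaining $\mathbf A_x$, and choose weights by optimizing the log determinant of a reweighted $\mathbf A_x^T\mathbf A_x$. The weights have total size $O(\operatorname{rank}\mathbf A)$, yet a step that is small in the weighted norm changes every slack by only a small relative amount. They never compute the weights exactly, and instead correct them from coarse estimates.

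Our plan for point location is analogous. Regard $|h(x)|$ as the slack of hyperplane $h$ at the unknown point. Find $d$ hyperplanes whose slacks control the others in this sense, learn those $d$ slacks to modest relative precision, and infer the remaining signs.

There are two obstacles. First, we cannot write down $\mathbf A_x$, since it depends on $x$. Second, the ratio of two slacks can be arbitrarily large, so no bounded number of queries can estimate it.

### 1.3 Our Contributions

We overcome the first obstacle with weights in $\{0,1\}$. Once the signs of some linear forms are known, any weighted sum of their absolute values is again a linear form. One query therefore tests whether a hyperplane is badly controlled by the current basis, and $O(\log d)$ more find an exchange that raises the determinant. The determinant itself is never evaluated. We show that two scans halve the number of surplus hyperplanes, at a polynomial loss in the quality of control.

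We overcome the second obstacle with a second set of weights, again defined by a convex program. It rescales the basis so that any $g$ coordinates dominate a $g/d$ fraction of the hyperplanes. We learn only the largest coordinates, pay in proportion to their number, and rescale again.

Together these steps resolve half of the hyperplanes with $O(d\log^2 d)$ queries. Applying them to the densest subspace, and encoding bases by flats, gives the bound in terms of $N$.

Several ingredients are borrowed.

- Exchanges that increase a determinant are classical [Knu85, AK08], and the log determinant potential goes back to Vaidya [Vai96].
- Our sampling lemma combines $\epsilon$-nets [HW87] with sample compression [LW86]. It resembles uniform sampling for leverage scores [CLM+15].
- Balancing the hyperplanes, passing to dense subspaces, and looking for a gap between scales follow the spirit of [KLM18, HKLM20]. Our balancing is a diagonal, piecewise linear analogue of radial isotropic position.

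As is standard in this model, we count only queries. The queries may have arbitrary real coefficients, and we make no claim about the time needed to build the tree.

### 1.4 Paper Organization

Sections 2 and 3 contain notation and preliminaries. Section 4 constructs the basis, and Section 5 uses it to infer signs. Section 6 gives the full algorithm and the main theorem. Section 7 gives applications.

## 2 Notation

**Forms.** We identify $h\in\mathbb R^d$ with the linear form $h(x)=\langle h,x\rangle$. For a vector $c$, we write $|c|$ for its coordinatewise absolute value and $\operatorname{supp}c$ for its support. We write $[r]=\{1,\dots,r\}$, and $\log$ is to base 2.

**Arrangements.** A *region* of a finite set $H$ of nonzero forms is a connected component of $\{x: h(x)\ne0\text{ for all }h\in H\}$. A *flat* is a subspace spanned by a possibly empty subset of $H$. We write $N(H)$ and $F(H)$ for the numbers of regions and flats.

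**Hulls.** For a finite set $Y$ of vectors, $\operatorname{absconv}(Y)=\{\sum_{y\in Y}\gamma_y y:\sum_y|\gamma_y|\le1\}$.

## 3 Preliminaries

### 3.1 The Problem

We are given a set $H$ of $n\ge1$ nonzero forms on $\mathbb R^d$, no two of them parallel. The point $x\in\mathbb R^d$ is unknown. A *query* names a form $q$ and returns $\operatorname{sign}q(x)\in\{-,0,+\}$.

A *linear decision tree* is a deterministic rule that chooses each query from the previous answers. Its *depth* is the largest number of queries it makes on any $x$. A form $h$ is *resolved* once the answers determine $\operatorname{sign}h(x)$. The goal is to resolve all of $H$. Affine hyperplanes are treated in Section 7.

### 3.2 Basic Tools

The first tool is how we substitute sums for maxima.

**Lemma 1 (Heavy Term).** *Let $f_1,\dots,f_q$ be forms known to be nonnegative at $x$, with $1\le q\le k$. There is a procedure* `pickHeavy` *that makes at most $\lceil\log k\rceil$ queries and returns $i$ with $f_i(x)\ge\frac1{2k}\sum_jf_j(x)$.*

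*Proof.* Split the indices into two parts of nearly equal size. Query the difference of the two sums and keep a part whose sum is at least as large as the other's. Repeat until one index is left. There are at most $\lceil\log k\rceil$ steps, each retains at least half of the sum, and $2^{\lceil\log k\rceil}\le2k$. ∎

The second is the $\epsilon$-net theorem for $\epsilon=1/4$.

**Theorem 2 ([HW87, BEHW89]).** *There is an absolute constant $C_0$ with the following property. Let $\mathcal R$ be a family of subsets of a finite set $E$, of VC dimension at most $v\ge 1$, and let $\delta\in(0,1)$. With probability at least $1-\delta$, a list of at least $C_0(v+\log(1/\delta))$ independent uniform samples from $E$ meets every member of $\mathcal R$ of size greater than $|E|/4$.*

## 4 Weighting the Hyperplanes

In this section and the next, $E$ is a finite set of nonzero forms spanning a subspace $V$ of dimension $k\ge1$. Here we find a basis of $V$ whose slacks control most of $E$.

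### 4.1 Sensitivity

**Definition 3 (Sensitivity).** Let $B$ be a basis of $V$ and let $\Gamma\ge1$. A form $h=\sum_{b\in B}c_bb$ is *$\Gamma$-sensitive* for $(B,x)$ if
$$\sum_{b\in B}|c_b|\,|b(x)|>\Gamma\,|h(x)|.$$

The left side is the maximum of $|h(\Delta)|$ over all steps $\Delta$ with $|b(\Delta)|\le|b(x)|$ for every $b\in B$. So if $h$ is not sensitive, a small relative change in the slacks of $B$ causes a small relative change in the slack of $h$. The definition is unaffected by negating $h$ or elements of $B$.

### 4.2 Reducing to a Sample

We first show that it suffices to control $O(k)$ forms, which can be chosen without knowing $x$.

**Lemma 4 (Sample).** *There is an absolute integer constant $C\ge2$ such that for every $E$ and $\Gamma\ge1$, some $S\subseteq E$ with $|S|\le Ck$ spans $V$ and has the following property. For every basis $B\subseteq S$ of $V$ and every $x$, if no element of $S$ is $\Gamma$-sensitive for $(B,x)$, then at most $|E|/4$ elements of $E$ are.*

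*Proof.* Fix a basis $B$ of $V$. Let $c(h)\in\mathbb R^k$ be the coefficient vector of $h$ and let $y=(b(x))_{b\in B}$. Then $h$ is sensitive exactly when both
$$|c(h)|\cdot|y|-\Gamma\,c(h)\cdot y>0\qquad\text{and}\qquad|c(h)|\cdot|y|+\Gamma\,c(h)\cdot y>0.$$
Each condition places $(c(h),|c(h)|)$ in a homogeneous halfspace of $\mathbb R^{2k}$, and such halfspaces have VC dimension at most $2k$. By Sauer's lemma, intersections of two of them cut out at most $(10e)^{4k}<2^{20k}$ subsets of any $20k$ points. So, as $x$ varies, the sets of sensitive forms have VC dimension at most $20k$.

Form a list of length $Ck$ consisting of a fixed basis of $V$ from $E$, followed by $(C-1)k$ independent uniform samples from $E$. Let $S$ be the set of its entries.

Fix a set $J$ of $k$ positions and condition on the entries there. Suppose they form a basis $B$. At least $(C-2)k$ independent samples lie outside $J$. Put $\delta=\frac12\binom{Ck}{k}^{-1}$, so that $\log(1/\delta)\le1+k\log(eC)$. For a large enough constant $C$,
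$$(C-2)k\ge C_0\bigl(20k+1+k\log(eC)\bigr).$$
By Theorem 2, with probability at least $1-\delta$ these samples meet the sensitive set of $(B,x)$ for every $x$ at which that set has more than $|E|/4$ elements. A union bound over $J$ shows that $S$ has the required property with probability at least $1/2$. ∎

The constant $C$ does not depend on $\Gamma$. We may therefore fix
$$\Gamma=(50k^3)^{\lceil\log(Ck)\rceil},\qquad\text{so that}\qquad\log\Gamma=O(\log^2(2k)). \tag{1}$$
From now on "sensitive" refers to this $\Gamma$. For each $E$ we fix one set $S$ as in Lemma 4.

### 4.3 Computing and Correcting the Weights

We begin by querying every form in $S$. Let $Z$ be the span of those that vanish at $x$. Let $S^+$ consist of the others, negated where necessary so that they are positive at $x$.

Evaluation at $x$ is well defined on the quotient $W=V/Z$, and $S^+$ spans $W$. Let $r=\dim W\le k$. In this subsection, bases and expansions refer to $W$, and distinct elements of $S^+$ are kept distinct even if their images coincide.

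For $h\in S^+$, define the rescaled vector $a_h=h/h(x)\in W$. Fix coordinates on $W$, and for $Y\subseteq S^+$ let
$$D(Y)=\det\sum_{h\in Y}a_ha_h^T.$$
This is $\det(\mathbf A_x^T\mathbf W\mathbf A_x)$, where $\mathbf A_x$ has rows $a_h$ and $\mathbf W$ is the diagonal indicator matrix of $Y$. It is monotone in $Y$. The algorithm knows neither $a_h$ nor $D$; they appear only in the analysis.

> $(B,M)=$ `scan`$(B,L,\tau)$
>
> 1. Set $M=\emptyset$.
> 2. For each $h\in L$ in a fixed order:
>    - (a) Expand $h=\sum_{b\in B}c_bb$ and query $\sum_b|c_b|\,b-\tau h$.
>    - (b) If the answer is $+$, choose $b$ by applying `pickHeavy` to the forms $|c_b|\,b$. Replace $b$ by $h$ in $B$, and add $h$ to $M$.

Here $B\subseteq S^+$ is a basis, $L\subseteq S^+\setminus B$, and $\tau\ge1$. To interpret a step, write
$$a_h=\sum_{b\in B}\gamma_ba_b,\qquad\text{where }\gamma_b=c_b\,b(x)/h(x).$$
An exchange occurs exactly when $\|\gamma\|_1>\tau$. In that case Lemma 1 gives
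$$|\gamma_b|\ge\|\gamma\|_1/(2k)>0 \tag{2}$$
for the chosen $b$. Hence $B$ remains a basis, and $D(B)$ is multiplied by $\gamma_b^2$.

The next lemma says that one scan brings the determinant close to its maximum, after which a second scan can make few large corrections.

**Lemma 5 (Halving the Surplus).** *Let $Y\subseteq S^+$ span $W$, with $|Y|=r+e$, and let $B_0\subseteq Y$ be a basis. Let $B_1$ be the basis returned by* `scan`$(B_0,Y\setminus B_0,1)$. *Let $M$ be the set returned by* `scan`$(B_1,Y\setminus B_1,50k^3)$. *Then $Y'=B_1\cup M$ satisfies $|Y'|\le r+e/2$, and*
$$a_h\in50k^3\operatorname{absconv}\{a_f:f\in Y'\}\qquad\text{for all }h\in Y.$$

*Proof.* During the first scan, call an element *alive* if it is in the current basis or has not yet been scanned. Initially all of $Y$ is alive, and at the end only $B_1$ is. Each of the $e$ steps removes one element $g$ from the alive set.

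We claim that $a_g$ is a combination of the rescaled vectors of the new basis, with coefficients of $\ell_1$ norm at most $4k$. If there is no exchange, then $g=h$ and $\|\gamma\|_1\le1$. If there is an exchange, then $g=b$ and
$$a_b=\frac1{\gamma_b}\Bigl(a_h-\sum_{b'\ne b}\gamma_{b'}a_{b'}\Bigr).$$
By (2) and $\|\gamma\|_1>1$, these coefficients have $\ell_1$ norm at most $(1+\|\gamma\|_1)/|\gamma_b|\le4k$.

Let $\mathbf A$ be the matrix whose rows are the rescaled vectors still alive after the step. Then $a_g=\mathbf A^T\beta$ with $\|\beta\|_2\le4k$. Since $\mathbf A(\mathbf A^T\mathbf A)^{-1}\mathbf A^T$ is an orthogonal projection,
$$\frac{\det(\mathbf A^T\mathbf A+a_ga_g^T)}{\det(\mathbf A^T\mathbf A)}=1+\beta^T\mathbf A(\mathbf A^T\mathbf A)^{-1}\mathbf A^T\beta\le1+16k^2\le(5k)^2.$$
Multiplying over the $e$ steps gives $D(Y)\le(5k)^{2e}D(B_1)$.

In the second scan, (2) shows that every exchange has $|\gamma_b|>25k^2$, so it multiplies $D(B)$ by more than $(5k)^4$. Since $D(B)\le D(Y)$ throughout, there are at most $e/2$ exchanges. Thus $|M|\le e/2$.

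Finally, every basis that occurs in the second scan is contained in $Y'$. An element of $Y\setminus Y'$ caused no exchange in that scan, so it had $\|\gamma\|_1\le50k^3$ with respect to one of these bases. For elements of $Y'$ the inclusion is trivial. ∎

**Theorem 6 (Weight Computation).** *There is a procedure* `computeBasis` *that makes $O(k\log(2k))$ queries and finds a basis $B\subseteq S$ of $V$, together with the signs of its elements, such that at most $|E|/4$ elements of $E$ are sensitive for $(B,x)$.*

*Proof.* Query $S$ as above and set $Y=S^+$. While $|Y|>r$, replace $Y$ by the set $Y'$ of Lemma 5.

The surplus $e=|Y|-r$ starts below $Ck$ and is at least halved each time. So there are at most $\lceil\log(Ck)\rceil$ repetitions. A repetition costs at most $2e(1+\lceil\log k\rceil)$ queries, and the surpluses sum to at most $2Ck$. This gives the query bound.

At the end $Y$ is a basis of $W$. Composing the inclusions of Lemma 5 and using (1), we get $a_h\in\Gamma\operatorname{absconv}\{a_b:b\in Y\}$ for all $h\in S^+$. Expansions in a basis are unique, so
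$$\sum_{b\in Y}|c_b|\,b(x)\le\Gamma h(x)\qquad\text{for all }h\in S^+.$$

Let $B$ consist of $Y$, with the original signs restored, and a basis of $Z$ chosen from $S$. The added forms vanish at $x$, so no element of $S^+$ is sensitive. An element of $S$ that vanishes at $x$ lies in $Z$, so both sides in Definition 3 are zero and it is not sensitive either. Lemma 4 completes the proof. ∎

## 5 Inferring Signs

We now use the basis to resolve half of $E$. Section 5.1 rescales the coordinates, Section 5.2 learns the largest of them, and Section 5.3 combines the two steps.

### 5.1 Balancing the Coordinates

Let $I\subseteq[r]$, let $\pi\in\mathbb R^I_{>0}$, and let $G\subseteq I$. We say that a nonzero $c\in\mathbb R^r$ is *led by* $G$ if $\operatorname{supp}c\subseteq I$ and $\max_{i\in I}|c_i|\pi_i$ is attained at some index in $G$.

**Lemma 7 (Balanced Weights).** *Let $R$ be a nonempty finite family of nonzero vectors in $\mathbb R^r$, with repetitions allowed. There are a nonempty $I\subseteq[r]$ and $\pi\in\mathbb R^I_{>0}$ such that every $G\subseteq I$ leads at least $|G|\,|R|/r$ members of $R$.*

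*Proof.* For $J\subseteq[r]$, let $R_J$ be the members of $R$ supported in $J$. Choose a nonempty $I$ maximizing $\rho=|R_I|/|I|$. Then $\rho\ge|R|/r$, and $|R_J|\le\rho|J|$ for all $J$. Define the convex piecewise linear function
$$f(z)=\sum_{c\in R_I}\ \max_{i\in\operatorname{supp}c}\bigl(z_i+\ln|c_i|\bigr)-\rho\sum_{i\in I}z_i,\qquad z\in\mathbb R^I.$$

We first show that $f$ is bounded below. It differs by a bounded amount from the function $f_0$ obtained by deleting the terms $\ln|c_i|$. Since $|R_I|=\rho|I|$, adding a constant to all coordinates leaves $f_0$ unchanged, so we may assume $z\ge0$. With $G_t=\{i\in I:z_i>t\}$,
$$f_0(z)=\int_0^\infty\bigl(|R_I|-|R_{I\setminus G_t}|-\rho|G_t|\bigr)\,dt\ge0,$$
because $|R_{I\setminus G_t}|\le\rho(|I|-|G_t|)$.

Being piecewise linear, convex and bounded below, $f$ has a minimizer $z$. Put $\pi_i=e^{z_i}$. The one-sided derivative of $f$ at $z$ along the indicator vector of $G$ is the number of vectors led by $G$, minus $\rho|G|$. This derivative is nonnegative, which proves the lemma. ∎

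### 5.2 Learning the Large Coordinates

Set
$$\eta=\frac1{4k\Gamma}\qquad\text{and}\qquad\Lambda=\frac{2k}\eta,$$
so that $\log\Lambda=O(\log^2(2k))$. The next lemma approximates *all* coordinates at a cost proportional to the number of large ones.

**Lemma 8 (Large Coordinates).** *Let $(u_i)_{i\in I}$ be forms known to be positive at $x$, with $1\le|I|\le k$. There is a procedure* `learnLarge` *that returns a nonempty $G\subseteq I$, a form $\theta$ with $\theta(x)>0$, and numbers $(\hat u_i)_{i\in I}$ such that*

1. *$u_i(x)\ge\theta(x)$ for all $i\in G$;*
2. *$|u_i(x)/\theta(x)-\hat u_i|\le\eta$ for all $i\in I$.*

*It makes $O(|G|\log\Lambda)$ queries.*

*Proof.* Let $q=|I|$. We extract indices $i_1,i_2,\dots$ one at a time, and only as needed, by applying `pickHeavy` to the forms not yet extracted. Let $U_j$ be the sum of the forms other than $u_{i_1},\dots,u_{i_{j-1}}$, with $U_j=0$ for $j>q$. The values $U_j(x)$ are nonincreasing in $j$, and
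$$U_j(x)/(2k)\le u_{i_j}(x)\le U_j(x)\qquad\text{for }j\le q. \tag{3}$$

For $g=1,2,4,\dots$, extract up to position $\min(2g,q)$, and use one query to test whether
$$\Lambda\,U_{2g+1}(x)\le U_g(x).$$
Stop at the first $g=2^a$ for which this holds. We pass from $g$ to $2g$ only when $2g<q$, so the process stops with $g\le q$. So far we have made $O(g\log(2k))$ queries.

Set $G=\{i_1,\dots,i_g\}$ and $\theta=U_g/(2k)$. Property 1 follows from (3). An index $i$ that was not extracted satisfies
$$u_i(x)\le U_{2g+1}(x)\le U_g(x)/\Lambda=\eta\,\theta(x),$$
so we set $\hat u_i=0$.

It remains to estimate the extracted coordinates. For each $p<a$ the test failed at $2^p$, so
$$U_{2^p}(x)<\Lambda\,U_{2^{p+1}+1}(x)\le\Lambda\,U_{2^{p+1}}(x).$$
For an extracted index $i_j$, let $p=\min(a,\lfloor\log j\rfloor)$. Then
$$u_{i_j}(x)\le U_{2^p}(x)\le\Lambda^{a-p}U_g(x)=\Lambda^{a-p+1}\eta\,\theta(x).$$
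Binary search with queries of the form $u_{i_j}-t\theta$ therefore finds $u_{i_j}(x)/\theta(x)$ to within $\eta$ in at most $(a-p+1)\lceil\log\Lambda\rceil$ steps. At most $2^{p+1}$ indices share a value of $p$. The total cost of these searches is at most
$$\lceil\log\Lambda\rceil\sum_{p=0}^a2^{p+1}(a-p+1)\le8g\lceil\log\Lambda\rceil.\qquad\blacksquare$$

### 5.3 Resolving Half of the Hyperplanes

> `resolveHalf`$(E)$
>
> 1. Compute $B$ by `computeBasis`. Let $b_1,\dots,b_r$ be its elements that do not vanish at $x$, negated where necessary to be positive there.
> 2. For $h\in E$, let $c(h)\in\mathbb R^r$ be the coefficients of $h$ on $b_1,\dots,b_r$. If $c(h)=0$, record $h(x)=0$. Let $R$ be the set of the other forms.
> 3. While $|R|>|E|/4$:
>    - (a) Obtain $(I,\pi)$ by applying Lemma 7 to $(c(h))_{h\in R}$.
>    - (b) Obtain $(G,\theta,\hat u)$ by applying `learnLarge` to the forms $u_i=b_i/\pi_i$, $i\in I$.
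>    - (c) For each $h\in R$ with $c(h)$ led by $G$, set $v_h=\sum_{i\in I}c_i(h)\pi_i\hat u_i$ and $m_h=\max_{i\in I}|c_i(h)|\pi_i$. If $|v_h|>m_h/(4\Gamma)$, record $\operatorname{sign}h(x)=\operatorname{sign}v_h$. Remove $h$ from $R$ in either case.

**Theorem 9.** *For every $x$,* `resolveHalf`$(E)$ *makes $O(k\log^2(2k))$ queries, records only correct signs, and records the signs of at least $|E|/2$ elements of $E$.*

*Proof.* The elements of $B$ omitted in step 1 vanish at $x$. Hence $h(x)=\sum_ic_i(h)b_i(x)$, and step 2 is correct.

Consider a form $h$ treated in step 3(c). Its coefficient vector is supported in $I$, so $h(x)=\sum_{i\in I}c_i(h)\pi_iu_i(x)$. By property 2 of Lemma 8,
$$\Bigl|\frac{h(x)}{\theta(x)}-v_h\Bigr|\le k\eta\,m_h=\frac{m_h}{4\Gamma}. \tag{4}$$
So any sign recorded for $h$ is correct.

Suppose that $h$ is not sensitive. Some $i\in G$ has $|c_i(h)|\pi_i=m_h$. By Definition 3 and property 1 of Lemma 8,
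$$\Gamma|h(x)|\ge|c_i(h)|\,b_i(x)=m_hu_i(x)\ge m_h\theta(x).$$
Together with (4), this gives $|v_h|\ge3m_h/(4\Gamma)$, so the sign of $h$ is recorded. Thus every form left unrecorded is either sensitive or still in $R$ at the end. By Theorem 6 and the stopping rule, there are at most $|E|/4+|E|/4$ such forms.

Finally we count queries. By Lemma 7, an iteration removes at least $|G|\,|R|/r\ge|G|\,|E|/(4k)$ forms from $R$. Therefore the loop terminates, and the sizes $|G|$ sum to at most $4k$ over all iterations. By Lemma 8 the loop makes $O(k\log\Lambda)=O(k\log^2(2k))$ queries. Theorem 6 bounds the cost of step 1. ∎

## 6 The Algorithm

In this section we prove our main result.

**Theorem 10.** *Let $H$ be a set of $n\ge1$ nonzero, pairwise nonparallel forms on $\mathbb R^d$. There is a deterministic linear decision tree that resolves all of $H$ and has depth*
$$O\Bigl(\min\bigl\{\,d\log^2(2d)\log(2+n/d),\ \ \log^3(2d)\log N(H)\,\bigr\}\Bigr).$$

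The algorithm always works in the subspace where the unresolved forms are densest.

> `locate`$(H)$
>
> 1. Set $R=H$.
> 2. While $R\ne\emptyset$:
>    - (a) Choose a nonzero subspace $V$ maximizing $|R\cap V|/\dim V$.
>    - (b) Run `resolveHalf`$(R\cap V)$ and remove from $R$ the forms whose signs it records.

By maximality, $R\cap V$ spans $V$. We bound the total dimension of the chosen subspaces in Lemma 11, and relate it to the number of flats in Lemma 12.

Fix $x$. Let $R_t$ and $V_t$ be the set and the subspace in round $t$. Put $k_t=\dim V_t$ and $\rho_t=|R_t\cap V_t|/k_t\ge1$. For $j\ge0$, say that round $t$ has *level* $j$ if $2^j\le\rho_t<2^{j+1}$. Let $X_j$ be the sum of the subspaces $V_t$ over the rounds of level $j$.

**Lemma 11.** *The sum of $k_t$ over the rounds of level $j$ is at most $\min\{4\dim X_j,\ 2n/2^j\}$.*

*Proof.* By Theorem 9, a round of level $j$ removes at least $2^jk_t/2$ forms. At most $n$ forms are ever removed, which gives the second bound.

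For the first, let $s$ be the first round of level $j$, if there is one. Every form removed at level $j$ lies in $R_s\cap X_j$. By the choice of $V_s$, this set has at most $\rho_s\dim X_j\le2^{j+1}\dim X_j$ elements. ∎

**Lemma 12.** *We have $\sum_{j\ge0}\dim X_j\le(2\lceil\log(2d)\rceil+1)\log F(H)$.*

*Proof.* Let $W_j=\sum_{i\ge j}X_i$ and $w_j=\dim W_j\ge\dim X_j$. Let $Q$ be the number of linearly independent sequences $(h_1,\dots,h_{w_0})$ of elements of $H$. We bound $Q$ from both sides.

*Lower bound.* Build such a sequence one term at a time, going through the levels in decreasing order, so that the first $w_j$ terms span $W_j$. Consider a position $s$ with $w_{j+1}<s\le w_j$, and let $P$ be the span of the earlier terms. Then $W_{j+1}\subseteq P\subsetneq W_j$, so some round $t$ of level $j$ has $V_t\not\subseteq P$. By the maximality of $\rho_t$,
$$|(R_t\cap V_t)\setminus P|\ge\rho_tk_t-\rho_t\dim(V_t\cap P)\ge\rho_t\ge2^j.$$
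Each of these forms is a valid choice for $h_s$. Therefore
$$\log Q\ge\sum_{j\ge0}j(w_j-w_{j+1})=\sum_{j\ge1}w_j.$$

*Upper bound.* Let $\ell=\lceil\log(2d)\rceil$, and label the positions $1,\dots,w_0$ by distinct $\ell$-bit strings. For an independent sequence, a bit $p\in[\ell]$ and a value $v\in\{0,1\}$, let $P_{p,v}$ be the span of the terms whose label has value $v$ in bit $p$. These are $2\ell$ flats.

For subsets of an independent set, the intersection of the spans is the span of the intersection. So intersecting the $\ell$ flats selected by the label of $s$ gives the line spanned by $h_s$. No two elements of $H$ are parallel, so this line determines $h_s$. Hence the $2\ell$ flats determine the sequence, and $Q\le F(H)^{2\ell}$.

Finally, the subsets of one independent sequence span $2^{w_0}$ distinct flats, so $w_0\le\log F(H)$. Adding this to $\sum_{j\ge1}w_j\le2\ell\log F(H)$ proves the lemma. ∎

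*Proof of Theorem 10.* By Theorem 9, every round removes at least one form and records only correct signs. So `locate` terminates and is correct. It makes $O(\log^2(2d)\sum_tk_t)$ queries.

By Lemma 11,
$$\sum_tk_t\le\sum_{j\ge0}\min\{4d,\ 2n/2^j\}=O\bigl(d\log(2+n/d)\bigr),$$
which gives the first bound. By Lemmas 11 and 12,
$$\sum_tk_t\le4\sum_{j\ge0}\dim X_j=O\bigl(\log(2d)\log F(H)\bigr).$$
The second bound follows because $F(H)\le N(H)$, by Lemma 16 in the appendix. ∎

## 7 Applications

We first show that the component counting bound of Dobkin and Lipton [DL78] is nearly tight for every arrangement. For affine hyperplanes, a query may be any affine function of $x$.

**Corollary 13.** *Let a nonempty finite set of affine hyperplanes cut $\mathbb R^d$ into $N$ regions. Both of the following problems have deterministic linear decision tree complexity between $\log N$ and $O(\log^3(2d)\log N)$:*

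1. *locating $x$ with respect to every hyperplane;*
2. *deciding whether $x$ lies on some hyperplane.*

*For the first problem, randomized trees with error probability at most $1/3$ also need depth $\Omega(\log N)$.*

*Proof.* Homogenize the hyperplanes and add the form $x_{d+1}$. The resulting arrangement in $\mathbb R^{d+1}$ has $2N$ regions. Applying Theorem 10 to the point $(x,1)$ gives the upper bound for both problems.

For the lower bound it suffices to treat the second problem. Take a tree of depth $D$, without constant queries. In each region choose a point at which no query of the tree vanishes. These $N$ points reach at most $2^D$ leaves. The inputs that reach a given leaf form a convex set, and a segment between different regions meets a hyperplane. So the points reach distinct leaves, and $D\ge\log N$.

For a randomized tree, choose one point in each region. Some fixing of the random choices locates at least $2N/3$ of them correctly. That tree has at least $2N/3$ leaves, so $3^D\ge2N/3$. ∎

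For $n\ge d\ge2$ forms in general position, $N(H)=2\sum_{i<d}\binom{n-1}{i}$, so $\log N(H)=\Omega(d\log(2+n/d))$. The first bound of Theorem 10 is therefore optimal up to the factor $\log^2(2d)$. We do not know whether this factor can be removed.

**Corollary 14.** *For any $n\ge2$ points in $\mathbb R^d$, a deterministic tree of depth $O(d\log^2(2d)\log n)$ sorts the points by their value under an unknown linear objective. The same bound holds for sorting them by Euclidean distance from an unknown point, and hence for exact nearest neighbor search.*

*Proof.* Each of the $\binom n2$ comparisons is the sign of $\langle p-p',x\rangle$ in the first case, and of $\|x-p\|^2-\|x-p'\|^2$ in the second. Both are affine in $x$. Homogenize, discard parallel copies, and apply Theorem 10. ∎

**Corollary 15.** *Let $P\subseteq\mathbb R^d$ be finite, and suppose that homogeneous halfspaces $\{q:\langle q,x\rangle\ge0\}$ induce $L$ distinct labelings of $P$. The labeling induced by an unknown such halfspace can be learned deterministically with $O(\log^3(2d)\log L)$ membership queries at points of $\mathbb R^d$. At least $\log L$ queries are necessary.*

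*Proof.* Membership queries at $q$ and $-q$ together determine $\operatorname{sign}\langle q,x\rangle$. Let $H$ be $P$ with zero and parallel copies removed. If $H$ is empty there is nothing to learn. Otherwise, distinct regions of $H$ give distinct labelings, so $N(H)\le L$ and Theorem 10 applies. The lower bound holds because each membership query has two outcomes. ∎

## A Technical Lemma

The following standard fact also follows from Zaslavsky's formula [Zas75].

**Lemma 16.** *For every finite set $H$ of nonzero, pairwise nonparallel forms, $F(H)\le N(H)$.*

*Proof.* We use induction on $|H|$, over all dimensions. If $H$ is empty, both numbers equal 1.

Otherwise fix $h\in H$ and let $H'=H\setminus\{h\}$. Let $H''$ consist of the restrictions of the forms of $H'$ to $\ker h$, keeping one from each parallel class. These restrictions are nonzero.

The hyperplane $\ker h$ splits in two exactly those regions of $H'$ that it meets, and the intersections are the regions of $H''$. Hence $N(H)=N(H')+N(H'')$.

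A flat of $H$ that does not contain $h$ is a flat of $H'$. The flats that contain $h$ correspond bijectively to the flats of $H''$, by restriction to $\ker h$. Hence $F(H)\le F(H')+F(H'')$, and the induction hypothesis finishes the proof. ∎
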